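\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ls}{\mathfrak{l}}
\newcommand{\sll}{\mathfrak{sl}}
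\newcommand{\so}{\mathfrak{so}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\red}{\HH_{\OO_2\uparrow\OO_1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cond}{$(\blacklozenge)$}

\title[Reductions for $\W$-algebras at all levels]{Quantum Hamiltonian reductions for $\W$-algebras at all levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the affine $\W$-algebra of a nilpotent orbit $\OO_2$ is a quantum Hamiltonian reduction of that of $\OO_1$ as soon as $\OO_1$ meets the degree $-1$ part of a good grading for $\OO_2$. This holds at every level and for all modules in the Kazhdan--Lusztig category. In type $A$, it connects any two comparable orbits and proves the conjectured factorisation into hook-type reductions. On the other hand, the $\W$-algebra of a distinguished orbit has no homogeneous reduction to that of a larger orbit. It follows that all comparable orbits are connected by homogeneous reductions exactly in types $A$, $B_2$ and $B_3$.
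\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a complex simple Lie algebra and $\V^\kk(\g)$ its universal affine vertex algebra at level $\kk\in\C$. Drinfeld--Sokolov reduction attaches to each nilpotent orbit $\OO\subset\g$ a cohomology functor $\HH^\bullet_\OO$ on $\V^\kk(\g)$-modules, and with it the $\W$-algebra $\W^\kk(\g,\OO)=\HH^0_\OO(\V^\kk(\g))$ \cite{FF90,KRW03}.

Write $\OO_1\le\OO_2$ if $\OO_1\subset\overline{\OO}_2$. For such a pair one expects that the reduction can be carried out in two stages (see \cite{Feh,FN}). That is, there should be a quantum Hamiltonian reduction $\red$ with
\begin{equation}\label{eq:stages}
\red^n\big(\W^\kk(\g,\OO_1)\big)\simeq\delta_{n,0}\,\W^\kk(\g,\OO_2).
\end{equation}

The first examples go back to Madsen and Ragoucy \cite{MR}, and further families appear in \cite{CFLN,FKN} and, for superalgebras, in \cite{CKLSS}. We know of three general results. Genra and Juillard \cite{GJ} prove \eqref{eq:stages} at all levels when the two good gradings are close to one another in a precise sense, and they announce an extension to modules. Fasquel and Nakatsuka \cite{FN} treat even gradings under a condition which covers all adjacent orbits in type $A$. They include the Kazhdan--Lusztig category $\KL^\kk(\g)$, but their level is generic. Butson and Nair \cite{BN} obtain reductions and inverse reductions in type $A$, at generic level and for $\hbar$-adic vertex algebras.

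\subsection*{Main results}
Throughout the paper, $\kk$ is an arbitrary complex number. The critical level is allowed.

\begin{theorem}\label{thm:A}
Suppose that $\OO_1$ meets the degree $-1$ subspace of a good grading for $\OO_2$. Then there is a BRST reduction $\red$ for which \eqref{eq:stages} holds as an isomorphism of vertex algebras. Moreover, for $M\in\KL^\kk(\g)$ there are natural isomorphisms of $\W^\kk(\g,\OO_2)$-modules
\begin{equation}\label{eq:modules}
\red^n\big(\HH^0_{\OO_1}(M)\big)\simeq\delta_{n,0}\,\HH^0_{\OO_2}(M).
\end{equation}
\end{theorem}

Thus the main theorem of \cite{FN} needs neither a generic level, nor even gradings, nor its grading condition. The hypotheses of \cite{FN} and \cite{GJ} are special cases in which the constraints are currents, and in the setting of \cite{FN} our complex is the one written there. In general the constraints are generators of arbitrary conformal weight, and they need not close linearly. The precise statement is Theorem~\ref{thm:main}.

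In type $A$ this settles \eqref{eq:stages} completely.

\begin{theorem}\label{thm:B}
For any orbits $\OO_1\le\OO_2$ in $\sll_N$, there is a BRST reduction satisfying \eqref{eq:stages} and \eqref{eq:modules}. If the partition of $\OO_2$ is obtained from that of $\OO_1$ by moving one box from row $j$ to row $i$, it is the reduction by $j-i$ commuting currents and a character.
\end{theorem}

We also obtain \cite[Conjecture A]{CFLN} and the isomorphisms predicted in \cite[Conjecture 4]{GJ}.

\begin{corollary}\label{cor:C}
For any partition $\lambda=[\lambda_1\ge\dots\ge\lambda_n]$ of $N$, the algebra $\W^\kk(\sll_N,\OO_\lambda)$ and the functor $\HH^0_{\OO_\lambda}$ on $\KL^\kk(\sll_N)$ are obtained by successive reductions of hook types $[\lambda_1,1,\dots,1],\ \dots,\ [\lambda_n]$.
\end{corollary}

It remains to ask whether \eqref{eq:stages} holds for all pairs in all types. We call a reduction \emph{homogeneous} if its differential preserves a conformal grading obtained by improving the stress tensor, and any auxiliary bosons have positive weight (Definition~\ref{def:hom}). Drinfeld--Sokolov reductions and the reductions of Theorem~\ref{thm:A} are homogeneous. For this class the answer is negative.

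\begin{theorem}\label{thm:D}
\leavevmode
\begin{enumerate}
\item There is a homogeneous reduction from $\OO_1$ to some orbit $\OO_2>\OO_1$ if and only if $\OO_1$ is not distinguished.
\item Every pair $\OO_1<\OO_2$ in $\g$ is joined by an increasing chain of homogeneous reductions if and only if $\g$ is of type $A$, $B_2$ or $B_3$.
\end{enumerate}
\end{theorem}

The smallest counterexample is the pair formed by the subregular and regular orbits of $G_2$. Two questions are left open. We do not exclude inhomogeneous complexes for distinguished orbits. Outside types $A$, $B_2$ and $B_3$, we do not list all the pairs that are connected.

The proof of Theorem~\ref{thm:A} moves linearly from one grading to the other and exchanges roots at finitely many critical values. This idea is due to Gomez, Gourevitch and Sahi, who used it for Whittaker models over local fields \cite{GGS17}; a hypothesis close to ours occurs in \cite[\S7]{GGS21}. Here each exchange is realised by an inner automorphism of a BRST complex. We then transfer the differential to the $\W$-algebra by the standard gauge argument for Maurer--Cartan elements. The difficulty is convergence. It is overcome by a Casimir bound, together with the fact that ghost number $p$ costs energy of order $p^2$.

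\subsection*{Organisation of the paper}
Notation is fixed in \S\ref{sec:prelim}, and root exchange is set up in \S\ref{sec:exchange}. The main theorem is stated in \S\ref{sec:main} and proved in \S\ref{sec:proof}. Type $A$ is treated in \S\ref{sec:A} and the other types in \S\ref{sec:other}.

\section{Preliminaries on $\W$-algebras}\label{sec:prelim}

\subsection{Good gradings}
We identify a $\frac12\Z$-grading of $\g$ with the semisimple element $\Gamma\in\g$ that defines it. A pair $(f,\Gamma)$ is \emph{good} if $f\in\g_{-1}$ and $\g^f\subset\g_{\le0}$. The last condition is equivalent to $\g_{<0}\subset[f,\g]$. For an $\sll_2$-triple $(e,h,f)$, the \emph{Dynkin grading} $h/2$ is good. If $f$ has degree $-1$ for any grading $\Gamma$, the triple can be chosen so that $\Gamma-h/2$ centralises it.

\subsection{BRST complexes}
Put $\V=\V^\kk(\g)$, with generating currents $J_a$ $(a\in\g)$. Let $\KL=\KL^\kk(\g)$ be the category of direct sums of $\Z_{\ge0}$-graded $\V$-modules on which $\g$ acts locally finitely. We write $D$ for the degree operator. Each such graded module is a union of submodules with finite-dimensional graded pieces.

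A \emph{free field algebra} is a finite tensor product of $\beta\gamma$-systems and $bc$-systems. Each $bc$-system is generated by a ghost $\varphi^*$ of cohomological degree $1$ and an antighost $\varphi$ of degree $-1$. A \emph{Hamiltonian} on a vertex superalgebra $A$ is a grading $\Delta$, called the weight, such that $\Delta(x_{(n)}y)=\Delta(x)+\Delta(y)-n-1$.

The quotient $A/\partial A$ is a Lie superalgebra for $[x,y]=x_{(0)}y$, and it acts on $A$-modules by zero modes. A \emph{charge} is an element $Q\in A/\partial A$ of cohomological degree $1$ with $[Q,Q]=0$. By a \emph{complex} $C=(F,Q)$ we mean a free field algebra $F$ together with a charge $Q$ of $\V\otimes F$. We set $C(M)=(M\otimes F,Q_{(0)})$.

Fix $\chi\in\g^*$. A subalgebra $\uu\subset\g$ of nilpotent elements is \emph{admissible} if $\chi([\uu,[\uu,\uu]])=0$. Put $\omega(a,b)=\chi([a,b])$ on $\uu$. Let $\Phi(\uu)$ be the $\beta\gamma$-system generated by fields $\Phi_a$, for $a\in\uu/\operatorname{rad}\omega$, with $[\Phi_a{}_\lambda\Phi_b]=\omega(a,b)$. Let $\Lambda(\uu)$ be the $bc$-system generated by $\varphi_a,\varphi_a^*$, for $a$ in a basis of $\uu$. The fields $J_a+\chi(a)+\Phi_a$ are $\uu$-currents of level zero. Hence
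\begin{equation}\label{eq:Q}
Q(\uu)=\sum_a\big(J_a+\chi(a)+\Phi_a\big)\varphi_a^*-\frac12\sum_{a,b}\varphi_a^*\varphi_b^*\varphi_{[a,b]}
\end{equation}
is a charge, and we put $C(\uu)=(\Phi(\uu)\otimes\Lambda(\uu),Q(\uu))$.

If $a$ has $\Gamma$-degree $j$, the \emph{$\Gamma$-weight} of $J_a$, $\Phi_a$ and $\varphi_a$ is $1-j$, and that of $\varphi_a^*$ is $j$. On a graded module in $\KL$, the $\Gamma$-weight is $D-\Gamma$.

\subsection{$\W$-algebras}
For a good pair $(f,\Gamma)$ with $f\in\OO$, take $\chi=(f,\cdot\,)$ and $C_{f,\Gamma}=C(\g_{>0})$. The cohomology of $C_{f,\Gamma}(M)$ is $\HH^\bullet_\OO(M)$. We use two known theorems, both valid at every level.

\begin{itemize}
\item[(W1)] \cite[Theorems 2.1 and 4.1]{KW04} We have $\HH^{n}_\OO(\V)=0$ for $n\ne0$, and $\W^\kk(\g,\OO)$ is realised as a vertex subalgebra of cocycles in $C_{f,\Gamma}(\V)$. It is freely generated by fields $W_a$, for $a$ in a homogeneous basis of $\g^f$, and $W_a$ has the same $\Gamma$-weight as $J_a$. For $a,b\in\g_0^f$, the field $W_a-J_a$ is quadratic in the free fields, the zero mode of $W_a$ is the natural action of $a$, and $[W_a{}_\lambda W_b]\in W_{[a,b]}+\C\lambda$.
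\item[(W2)] \cite{Ara15} If $\Gamma$ is the Dynkin grading, then $\HH^n_\OO(M)=0$ for all $n\neq0$ and $M\in\KL$.
\end{itemize}
The second statement is proved for finitely generated modules and passes to direct limits. We extend it to all good gradings in Corollary~\ref{cor:indep}.

\section{Root exchange}\label{sec:exchange}

An \emph{isomorphism} of complexes $(F,Q)\simeq(F',Q')$ is an isomorphism $\V\otimes F\to\V\otimes F'$ taking $Q$ to $Q'$ which is a composite of maps of two kinds:
\begin{itemize}
\item linear changes of the free field generators;
\item automorphisms $\exp(X_{(0)})$, where $X$ has cohomological degree $0$ and $X_{(0)}$ is locally nilpotent on $M\otimes F$ for all $M\in\KL$.
\end{itemize}
It induces isomorphisms $C(M)\simeq C'(M)$ which are natural in $M$ and respect vertex algebra and module structures.

The letters $K,K',\dots$ denote tensor products of finitely many copies of $\beta\gamma\otimes bc$, with the charge $Q_K=\sum\beta\varphi^*$. By the Poincar\'e lemma, the cohomology of $K$ is $\C$. We write $C\approx C'$ if $C\otimes K\simeq C'\otimes K'$ for some $K,K'$.

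\begin{lemma}\label{lem:exchange}
Let $\uu$ be admissible, and let $\uu'\subset\uu$ be a subspace containing its $\omega$-orthogonal $\uu'^\perp$ in $\uu$. Then $\uu'$ is admissible and $C(\uu)\simeq C(\uu')\otimes K$.
\end{lemma}

\begin{proof}
We have $\uu'\supset\operatorname{rad}\omega\supset[\uu,\uu]$, so $\uu'$ is an admissible ideal. If $\uu'\neq\uu$, choose $b\in\uu'^\perp$ outside the radical. Then $\uu'\subset b^\perp$, and the pair $\uu'\subset b^\perp$ again satisfies the hypothesis. By induction we may assume $\uu'=b^\perp$.

Choose $a$ with $\omega(a,b)=1$, and put $\beta=\Phi_a$, $\gamma=\Phi_b$ and $\varphi^*=\varphi_a^*$. Then $\Phi(\uu)=\Phi(\uu')\otimes\beta\gamma$, and for $y\in\uu'$ the field $\Phi_y$ of $\Phi(\uu)$ equals that of $\Phi(\uu')$ plus $\omega(a,y)\gamma$. Let $A=\V\otimes\Phi(\uu')\otimes\Lambda(\uu')$, and let $A[\gamma]$ be the subalgebra generated by $A$ and $\gamma$. Then
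\[
Q(\uu)=Q'+(\beta+J)\varphi^*,\qquad Q'\in A[\gamma],\qquad Q'|_{\gamma=0}=Q(\uu').
\]
Here $J\in A$ is the sum of $J_a+\chi(a)$ and the ghost current of $\ad a|_{\uu'}$. Since $a$ is nilpotent, $[J_\lambda J]=0$. The part of $[Q(\uu),Q(\uu)]=0$ linear in $\varphi^*$ says that $Q'_{(0)}(\beta+J)=0$.

Put $X=\gamma J$, so that
\[
X_{(0)}=\sum_{n\ge0}\big(\gamma_{(-n-1)}J_{(n)}+J_{(-n-1)}\gamma_{(n)}\big).
\]
All the modes in this sum commute. For $n\ge0$, the modes $J_{(n)}$ and $\gamma_{(n)}$ are locally nilpotent when $M\in\KL$, and almost all of them kill a given vector. Hence $X_{(0)}$ is locally nilpotent.

The automorphism $g=\exp(X_{(0)})$ fixes $J$ and $\varphi^*$, and it sends $\beta+J$ to $\beta$. It preserves $A[\gamma]$ and is the identity there modulo $\gamma$ and its derivatives. So $Y=gQ'\in A[\gamma]$ satisfies $Y|_{\gamma=0}=Q(\uu')$ and
\[
\frac{\delta Y}{\delta\gamma}=-Y_{(0)}\beta=0.
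\]
If $Y_d$ is the component of degree $d$ in $\gamma$ and its derivatives, Euler's identity gives $d\,Y_d\equiv\gamma\,\delta Y_d/\delta\gamma=0$ modulo total derivatives. Therefore $gQ(\uu)=Q(\uu')+\beta\varphi^*$ as charges.
\end{proof}

Let $F'$ be a free field algebra. Attach a positive integer $m$ to each of its $bc$-systems, and define a grading $p$ by $p(\varphi^*)=m=-p(\varphi)$ on these systems and $p=0$ on all other generators. A complex $(F\otimes F',Q+Q')$ is an \emph{extension of $(F,Q)$ by $F'$} if, for some such grading, $Q'$ is a sum of terms with $p>0$. We write $C\preceq_{F'}C'$ if some $C'\otimes K'$ is isomorphic to an extension of some $C\otimes K$ by $F'$.

\begin{lemma}\label{lem:trans}
If $C\preceq_{F'}C'$ and $C'\preceq_{F''}C''$, then $C\preceq_{F'\otimes F''}C''$.
\end{lemma}

\begin{proof}
Let $C'\otimes K_1\simeq E$, where $E$ extends $C\otimes K_2$ with grading $p'$. Let $E'$ extend $C'\otimes K_3$ with grading $p''$. Apply the first isomorphism, tensored with the identity of $K_3\otimes F''$, to $E'\otimes K_1$. It preserves $p''$, so the result is an extension of $E\otimes K_3$. This is an extension of $C\otimes K_2\otimes K_3$ for the grading $p'+mp''$ with $m$ large.
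\end{proof}

\section{Quantum Hamiltonian reductions}\label{sec:main}

Let $(f_1,\Gamma_1)$ and $(f_2,\Gamma_2)$ be good pairs with $f_i\in\OO_i$ and $[\Gamma_1,\Gamma_2]=0$. They define a bigrading $\g=\bigoplus\g_{i,j}$. Our only assumption is
\begin{equation*}
f_1\in\g_{-1,-1},\qquad f_\circ:=f_2-f_1\in\bigoplus_{i\ge0}\g_{i,-1}.\tag{$\blacklozenge$}
\end{equation*}
For $i=1,2$, write $C_i=C_{f_i,\Gamma_i}$ and $\W_i=\W^\kk(\g,\OO_i)$, and let $\Delta_i$ be the $\Gamma_i$-weight. The element $Z=\Gamma_2-\Gamma_1$ lies in $\g^{f_1}\cap\g_{0,0}$. So $\W_1$ is graded by both $\Delta_1$ and $\Delta_2=\Delta_1-(W_Z)_{(0)}$, and we choose its generators $W_a$ bihomogeneous. Set
\[
\rr=\g^{f_1}\cap\g_{\bullet,>0},\qquad \rr_{1/2}=\g^{f_1}\cap\g_{\bullet,1/2}.
\]
Let $F=\Phi\otimes\Lambda(\rr)$, where $\Phi$ is a $\beta\gamma$-system with $\dim\rr_{1/2}$ generators. These generators have weight $\frac12$ for both $\Delta_1$ and $\Delta_2$.

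\begin{theorem}\label{thm:main}
Assume \cond. There is a charge $Q$ of $\W_1\otimes F$, of $\Delta_2$-weight $1$, with the following properties.
\begin{enumerate}
\item The functor $\red^\bullet(N)=\HH^\bullet(N\otimes F,Q_{(0)})$ satisfies \eqref{eq:stages} and \eqref{eq:modules}. If $\V\to A$ is a homomorphism of vertex algebras with $A\in\KL$, then \eqref{eq:modules} for $A$ is an isomorphism of vertex algebras, compatible with \eqref{eq:modules} for the $A$-modules in $\KL$.
\item For $a$ running over a bihomogeneous basis of $\rr$,
\[
Q=\sum_a(W_a+S_a)\varphi_a^*+(\text{terms containing an antighost}).
\]
Here $S_a$ is a differential polynomial in $\Phi$ and in the generators of $\W_1$ of smaller $\Delta_1$-weight than $W_a$.
\item If $\rr\subset\g_{0,\bullet}$, then $Q$ is the standard charge \eqref{eq:Q} for $\uu=\rr$ and $\chi=(f_\circ,\cdot\,)$, with $J_a$ replaced by $W_a$.
\end{enumerate}
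\end{theorem}

\begin{remark}
The conditions of \cite{FN} and those of \cite{GJ} both include $f_\circ\in\g_{0,-1}$ and imply $\g_{\bullet,>0}\subset\g_{\ge0,\bullet}$. So they fall under (3). Condition \cond\ also holds for the Dynkin gradings whenever $f_1$ and $f_\circ$ belong to commuting $\sll_2$-triples.
\end{remark}

Theorem~\ref{thm:A} follows from Theorem~\ref{thm:main} and the next lemma.

\begin{lemma}\label{lem:orbit}
Let $\Gamma_2$ be a good grading for an element of $\OO_2$, and let $f_1$ have $\Gamma_2$-degree $-1$. Then $f_1\in\overline{\OO}_2$, and $f_1$ has a good grading $\Gamma_1$ commuting with $\Gamma_2$. For any such $\Gamma_1$, there is a good pair $(f_2,\Gamma_2)$ with $f_2\in\OO_2$ which satisfies \cond.
\end{lemma}

\begin{proof}
A suitable Dynkin grading commutes with $\Gamma_2$. Let $G_0$ be the connected group with Lie algebra $\g_{\bullet,0}$. By goodness, the $G_0$-orbit of the given element of $\OO_2$ is open in $\g_{\bullet,-1}$, whence $f_1\in\overline{\OO}_2$.

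Put $U=\bigoplus_{i\ge0}\g_{i,-1}$. Since $\g_{<0,\bullet}\subset[f_1,\g]$, we have $\g_{\bullet,-1}=[\g_{\bullet,0},f_1]+U$. So the action map $G_0\times(f_1+U)\to\g_{\bullet,-1}$ is dominant, and $f_1+U$ meets the open orbit.
\end{proof}

A chain of such reductions can be merged into one complex, at the price of homogeneity.

\begin{corollary}\label{cor:chain}
Suppose that $\OO_1$ and $\OO_2$ are joined by a chain of orbits in which each step satisfies the hypothesis of Theorem~\ref{thm:A}. Then there are a free field algebra $F$ and a charge of $\W_1\otimes F$ satisfying Theorem~\ref{thm:main}\,(1).
\end{corollary}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:chain}}\label{sec:proof}

\subsection{Moving the grading}\label{ssec:move}

\begin{proposition}\label{prop:ext}
Under \cond, we have $C_1\preceq_FC_2$.
\end{proposition}

\begin{proof}
Take $\chi=(f_2,\cdot\,)$, and put $\Gamma(t)=\Gamma_1+tZ$ for $0\le t\le1$. Let $\vv_t$ be the sum of the eigenspaces of $\Gamma(t)$ with eigenvalue $>\frac12$, and let $\ww_t$ be the eigenspace for $\frac12$. Set $\uu_t=\vv_t\oplus\ww_t$, and split $\ww_t=\ww_t^-\oplus\ww_t^0\oplus\ww_t^+$ according to the sign of $Z$. We have $\ww_t^\pm=0$ for all but finitely many $t$. The values of $\uu_s$ for $s$ just below and just above $t$ are
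\[
\uu_{t-}=\vv_t\oplus\ww_t^-\oplus\ww_t^0,\qquad\uu_{t+}=\vv_t\oplus\ww_t^0\oplus\ww_t^+.
\]

By \cond, the form $(f_1,\cdot\,)$ is supported on $\g_{1,1}$, where $\Gamma(t)=1$ and $Z=0$. The form $(f_\circ,\cdot\,)$ is supported on $\bigoplus_{i\le0}\g_{i,1}$, where $\Gamma(t)\le t$ and $Z>0$. It follows that $\uu_t$ is admissible and that
\[
[\uu_t,\uu_t]\subset\vv_t\subset\operatorname{rad}\omega,\qquad\omega(\ww_t^-,\ww_t^-\oplus\ww_t^0)=0.
\]
For $t<1$, the form $\omega$ agrees on $\uu_t$ with $\omega_1=(f_1,[\cdot,\cdot])$. Also $C(\uu_0)=C_1$ and $C(\uu_1)=C_2$.

The form $\omega_1$ pairs opposite $Z$-degrees, and its radical on $\ww_t$ is $\rr(t)=\g^{f_1}\cap\ww_t$. Since $\Gamma_1\le0$ on $\g^{f_1}$, we have
\[
\rr(t)\subset\ww_t^+,\qquad\rr(0)=0,\qquad\rr=\bigoplus_{0<t\le1}\rr(t).
\]
In particular $\uu_{t+}^\perp\subset\vv_t\oplus\ww_t^+\subset\uu_{t+}$ for $t<1$. Lemma~\ref{lem:exchange} gives $C(\uu_t)\approx C(\uu_{t+})$.

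For $t>0$, define
\[
\rr'(t)=\{y\in\ww_t^0\oplus\ww_t^+\mid\omega(y,\ww_t^-\oplus\ww_t^0)=0\}.
\]
Let $y\in\rr'(t)$ be nonzero, and let $y_z$ be its leading term, that is, its component of highest $Z$-degree $z\geq0$. For $b\in\ww_t$ of $Z$-degree $-z$ we have $\omega_1(y_z,b)=\omega(y,b)=0$. So $y_z\in\rr(t)$. On the other hand,
\[
\dim\rr'(t)\ge\dim\ww_t^+-\dim\ww_t^-=\dim\rr(t).
\]
Hence $\rr'(t)$ has a basis whose leading terms form a basis of $\rr(t)$. We use it to identify $\Lambda(\rr'(t))$ with $\Lambda(\rr(t))$. For $t<1$ we simply have $\rr'(t)=\rr(t)$.

Put $\nn_t=\uu_{t-}\oplus\rr'(t)$. Then $\nn_t^\perp\subset\uu_{t-}^\perp=\vv_t\oplus\ww_t^-\oplus\rr'(t)\subset\nn_t$, so $C(\uu_t)\approx C(\nn_t)$ by Lemma~\ref{lem:exchange}.

The two summands of $\nn_t$ are orthogonal. The form $\omega$ vanishes on $\rr'(t)$ for $t<1$. It is nondegenerate on $\rr'(1)$: indeed it is nondegenerate on $\ww_1$, so a vector of $\rr'(1)$ orthogonal to $\rr'(1)$ lies in $\uu_{1-}^{\perp\perp}=\uu_{1-}$ and is zero. We take for $\Phi$ the $\beta\gamma$-system of $\rr'(1)$, noting that $\rr(1)=\rr_{1/2}$.

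Since $[\nn_t,\nn_t]\subset\uu_{t-}$, every term of $Q(\nn_t)-Q(\uu_{t-})$ contains a ghost of $\rr'(t)$ and no antighost of $\rr'(t)$. So $C(\nn_t)$ is an extension of $C(\uu_{t-})$, by $\Lambda(\rr(t))$ if $t<1$ and by $\Phi\otimes\Lambda(\rr(1))$ if $t=1$. Now let $t$ run from $0$ to $1$ and apply Lemma~\ref{lem:trans}.
\end{proof}

\begin{corollary}\label{cor:indep}
If $(f,\Gamma)$ and $(f',\Gamma')$ are good pairs for the same orbit, then $C_{f,\Gamma}\approx C_{f',\Gamma'}$. In particular, \textup{(W2)} holds for every good grading.
\end{corollary}

\begin{proof}
Compare $(f,\Gamma)$ with a Dynkin pair $(f,h/2)$ such that $[h,\Gamma]=0$. Then \cond\ holds with $f_\circ=0$ and $\rr=0$, so $F=\C$. Any two Dynkin pairs of an orbit are conjugate by a product of exponentials of nilpotent elements.
\end{proof}

For the $\W$-algebra itself, this independence is known \cite{AKM,GJ}.

\subsection{A lower bound on weights}
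Let $\{x_i\}$ and $\{x^i\}$ be dual bases of $\g$. On a graded module in $\KL$, the operator
\[
\Omega=\sum_i\Big(x^i_{(0)}x_{i,(0)}+2\sum_{n>0}x^i_{(-n)}x_{i,(n)}\Big)-2(\kk+\mathsf h^\vee)D
\]
is locally finite and commutes with $D$ and with all modes. A graded module \emph{lies in the block $\zeta\in\C$} if $\Omega-\zeta$ is locally nilpotent on it. Every object of $\KL$ is a direct sum of such modules, and $\V$ lies in the block $0$.

Let $\uu=\g_{>0}$ for the grading $\Gamma_1$. Let $d_{\mathrm{st}}$ be the differential on $M\otimes\Lambda(\uu)$ defined by \eqref{eq:Q} without the terms $\chi(a)$ and $\Phi_a$. We define a second grading $\eps$, the \emph{energy}. It equals $D$ on $M$, and $\eps(\varphi_a)=1$, $\eps(\varphi^*_a)=0$. Then $d_{\mathrm{st}}$ preserves both $\eps$ and $\Delta_1$.

\begin{lemma}\label{lem:bound}
For each $\zeta$ there is $n_0$ such that, for all $M$ in the block $\zeta$, the cohomology of $(M\otimes\Lambda(\uu),d_{\mathrm{st}})$ is concentrated in weights $\Delta_1\ge-n_0$.
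\end{lemma}

\begin{proof}
First let $M$ be a Weyl module, induced from the simple $\g$-module $L_\lambda$ placed in degree $n\ge0$. Let $\uu_-$ be the Lie algebra spanned by the modes $J_{a,(-m)}$ with $a\in\uu$ and $m\ge1$. Let $\Lambda^*\subset\Lambda(\uu)$ be the subalgebra generated by the ghosts.

Filter the complex by the number of ghosts; this filtration is finite in each energy. The first differential computes the homology of $\uu_-$ with coefficients in $M\otimes\Lambda^*$. This module is free over $U(\uu_-)$, because $M$ is. So its homology has the same character as $(M/\uu_-M)\otimes\Lambda^*$. The ghosts have positive weight, and so do the modes $J_{a,(-m)}$ with $a\in\g_{\le0}$ and $m\ge1$. By the PBW theorem, all weights in the cohomology are therefore at least $n-c|\lambda|$, where $c$ depends only on $\Gamma_1$.

If $M$ lies in the block $\zeta$, then
\[
|\lambda|^2\le(\lambda,\lambda+2\rho)=2(\kk+\mathsf h^\vee)n+\zeta.
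\]
Hence $n-c|\lambda|\ge-n_0$ for some $n_0$ independent of $(\lambda,n)$.

Now fix an energy $e$. We prove the bound in energy $e$ for all $M$ in the block that are concentrated in degrees $\ge n$, by descending induction on $n$. It is trivial for $n>e$. The module induced from $M_n$ is a direct sum of Weyl modules in the block. Its map to $M$ has kernel and cokernel in degrees $>n$. The long exact sequences complete the induction.
\end{proof}

\subsection{Transfer to the $\W$-algebra}

\begin{proposition}\label{prop:transfer}
Let $(f_1,\Gamma_1)$ be any good pair and $F$ any free field algebra. Every extension of $C_1\otimes K$ by $F$ is isomorphic to an extension whose additional term is a charge $Q$ of $\W_1\otimes F$. For $M\in\KL$, its cohomology is naturally isomorphic to $\HH^\bullet(\HH^0_{\OO_1}(M)\otimes F,Q_{(0)})$, compatibly with vertex algebra and module structures.
\end{proposition}

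\begin{proof}
Write $E(M)=C_1(M)\otimes K$, with charge $Q_E$ and differential $\delta$. The charge of the extension is $Q_E+\sum_{p>0}Q_p$.

\emph{Step 1: two gradings.}
Extend the energy $\eps$ by giving energy $\frac12$ to all generators of $\Phi(\uu)$, $K$ and $F$. Then $\delta=\delta_0+\delta'$, where $\delta_0=d_{\mathrm{st}}+(Q_K)_{(0)}$ preserves the energy and $\delta'$ lowers it.

Extend $\Delta_1$ to a Hamiltonian $\Delta$ for which all free field generators are homogeneous, $Q_K$ has weight $1$, the bosons of $F$ have weight $\frac12$, and every $Q_p$ has weight $\le1$. Here and below, ``weight $\le1$'' means that all components have weight at most $1$. The last condition can be achieved by subtracting a large multiple of $p$.

A product of $m$ distinct creation modes of one fermion of $F$ has energy at least $m^2/2$. On $F$, both $p$ and $\Delta-\eps$ are linear combinations of ghost numbers. So there are $c_1,c_2>0$ with
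\begin{equation}\label{eq:quad}
\eps\ge c_1p^2,\qquad\Delta\ge c_1p^2-c_2\qquad\text{on }F.
\end{equation}
The first inequality also holds on $E(M)\otimes F$.

Let $M$ lie in a block. By Lemma~\ref{lem:bound}, the weights in the $\delta_0$-cohomology of $E(M)$ are bounded below. Filtering by energy shows the same for $\HH^0_{\OO_1}(M)$. With \eqref{eq:quad}, we obtain:
\begin{itemize}
\item[$(*)$] For each $n$ and all large $p$, the part of $E(M)\otimes F$ with $\Delta\le n$ and degree $p$ is $\delta_0$-acyclic, and the corresponding part of $\HH^0_{\OO_1}(M)\otimes F$ is zero.
\end{itemize}

\emph{Step 2: gauge transformations.}
Let $B=E(\V)\otimes F$ and $B'=\W_1\otimes F$, and put $L=B/\partial B$ and $L'=B'/\partial B'$. By (W1), the inclusion $(B',0)\to(B,\delta)$ is a quasi-isomorphism. In degree $p>0$ the operator $\partial$ is injective, so $(L'_p,0)\to(L_p,\delta)$ is a quasi-isomorphism too.

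If $X\in L_p$ with $p>0$, then $X_{(0)}$ is locally nilpotent on $E(M)\otimes F$. Indeed, each application raises $p$ by at least $1$ and the energy by a bounded amount, while $\eps\ge c_1p^2$.

Suppose that $Q_j\in L'$ for all $j<p$. The equation for a charge gives
\[
2\,\delta Q_p+\sum_{0<j<p}[Q_j,Q_{p-j}]=0.
\]
The sum is exact and lies in $L'_p$, so it vanishes. Thus $\delta Q_p=0$, and $Q_p=Q_p'+\delta X_p$ with $Q'_p\in L'_p$. As $\delta$ is homogeneous, we may take $X_p\in L_p$ of cohomological degree $0$ and of weight $\le1$. The automorphism $\exp(X_{p,(0)})$ fixes the terms of degree less than $p$, replaces $Q_p$ by $Q'_p$, and keeps all weights $\le1$.

We show that this process can be made to stop. By $(*)$ for $M=\V$ and the injectivity of $\partial$, there is $p_0$ such that the part of $L_p$ of weight $\le1$ is $\delta_0$-acyclic for all $p\ge p_0$. For such $p$, descending induction on the energy gives $Q_p=\delta X_p$, where the energy of $X_p$ does not exceed that of $Q_p$.

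After the first $p_0-1$ transformations, choose $c$ such that every term of the charge satisfies $\eps\le1+cp$. The elements with $p\geq0$ satisfying this inequality span a Lie subalgebra of $L$. All later $X_p$, and hence all later charges, lie in it. By \eqref{eq:quad}, this subalgebra is zero in large degree $p$.

So after finitely many steps the charge is $Q_E+Q$ with $Q\in\bigoplus_{p>0}L'_p$. Since $\delta Q=0$, we have $[Q,Q]=0$.

\emph{Step 3: cohomology.}
We may assume that $M$ lies in a block. For a $\Delta$-graded complex $(N,\delta)$ of $\W_1$-modules, let $T(N)=N\otimes F$ with differential $\delta+Q_{(0)}$. Let $T_{n,q}(N)$ be its subcomplex defined by $\Delta\le n$ and $p\ge q$. Call $N$ \emph{tame} if, for each $n$, the complex $T_{n,q}(N)$ is acyclic for all large $q$. If two terms of a short exact sequence are tame, so is the third. We note three more facts.

(a) \emph{If $N$ is tame and acyclic, then $T(N)$ is acyclic.} The quotient $T_{n,q}/T_{n,q+1}$ has differential $\delta$, so it is acyclic. By descending induction on $q$, every $T_{n,q}(N)$ is acyclic, and $T(N)$ is their union.

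(b) \emph{If $N$ is acyclic and zero in negative degrees, then it is tame.} The component of top $N$-degree of a cocycle in $T_{n,q}(N)$ is $\delta$-closed, hence of the form $\delta y$. Subtracting $(\delta+Q_{(0)})y$ lowers the top $N$-degree, and this process terminates.

(c) \emph{Both $\HH^0_{\OO_1}(M)$ and $E(M)$ are tame.} The first claim is contained in $(*)$. For the second, filter $T_{n,q}(E(M))$ by $\eps-cp$, with $c$ an integer so large that $Q_{(0)}$ lowers this quantity strictly. The filtration is exhaustive, and it is bounded below by \eqref{eq:quad}. The associated graded differential is $\delta_0$, so $(*)$ applies.

Let $\tau(M)\subset E(M)$ be the sum of the negative degree parts and the cocycles of degree $0$. It is a subcomplex of $\W_1$-modules. By Corollary~\ref{cor:indep}, both $E(M)/\tau(M)$ and the kernel of $\tau(M)\to\HH^0_{\OO_1}(M)$ are acyclic. The former is tame by (b). By (c), it follows that $\tau(M)$ and the kernel are tame. Hence, by (a), the natural maps
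\[
T(E(M))\longleftarrow T(\tau(M))\longrightarrow T(\HH^0_{\OO_1}(M))
\]
are quasi-isomorphisms. If $M$ is a vertex algebra over $\V$, they are homomorphisms of differential graded vertex algebras, and the maps for $M$-modules are compatible with them.
\end{proof}

Propositions~\ref{prop:ext} and~\ref{prop:transfer}, together with Corollary~\ref{cor:indep}, prove Theorem~\ref{thm:main}\,(1). They also prove Corollary~\ref{cor:chain}, because Lemma~\ref{lem:trans} and Corollary~\ref{cor:indep} give $C_1\preceq_F C_2$ for the two ends of a chain.

\subsection{The shape of the charge}
The charge $Q_E+Q$ was obtained from that of $C(\nn_1)\otimes K'$ by two kinds of automorphisms. The first are the maps $\exp((\gamma J)_{(0)})^{\pm1}$ of Lemma~\ref{lem:exchange}, used at parameters $t<1$. The second are the maps $\exp(X_{p,(0)})$. We follow two properties through them.

\emph{Weights.} The charge of $C(\nn_1)$ has $\Delta_2=1$ and $\Delta_1\le1$. Indeed, the lower terms of a basis vector of $\rr'(1)$ have larger $\Gamma_1$-degree than its leading term, and $\Gamma_1\le0$ on $\rr$.

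For $t<1$, all the subalgebras in \S\ref{ssec:move} are bigraded and $\omega=\omega_1$ is bihomogeneous. So the vectors $a,b$ of Lemma~\ref{lem:exchange} can be chosen bihomogeneous. Then $\gamma J$ has $\Delta_2=1$ and $\Delta_1\le1$. In Proposition~\ref{prop:transfer} we can therefore take $\Delta=\Delta_1$ and choose each $X_p$ of $\Delta_2$-weight $1$. Hence $Q$ has $\Delta_2=1$ and $\Delta_1\le1$.

\emph{Independence of the constraints.} For a freely generated vertex superalgebra $A$, the Poisson superalgebra $R(A)=A/A_{(-2)}A$ is the free supercommutative algebra on the generators. In $R(B)$, let $\mm$ be the ideal generated by the free fields and the elements $J_a+\chi(a)$ for $a\in\g$.

The charge of $C(\nn_1)\otimes K'$ lies in $\mm^2$. Modulo $\mm^3$ it has the form $\sum\xi_i\varphi_i^*$, where the sum is over all ghosts and the $\xi_i\in\mm/\mm^2$ are linearly independent modulo the generators of $\Phi$.

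Each $\gamma J$ lies in $\mm^2$ and does not involve $\Phi$. Each monomial of $X_p$ contains a ghost and an antighost. So all our automorphisms preserve $\mm$ and fix the generators of $\Phi$ in $\mm/\mm^2$. The property above is a rank condition, so it also holds for $Q_E+Q$.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(2)]
Integrating by parts, write the terms of $Q$ without antighosts as $\sum_aT_a\varphi_a^*$, with $T_a\in\W_1\otimes\Phi$. If $a\in\g_{i,j}$, then $T_a$ has $\Delta_2=1-j$ and $\Delta_1\le1-i$.

Let $\overline T_a\in R(\W_1)=\C[W_b]$ be its image at $\Phi=0$, and let $P$ be the point of $\operatorname{Spec}R(\W_1)$ defined by $\mm$. We have just seen that the $\overline T_a$ vanish at $P$ and have independent differentials there.

The ideal $\mm$ is $\Delta_2$-homogeneous. So $(\partial\overline T_a/\partial W_b)(P)$ vanishes unless $b\in\g_{i',j}$ with $i'\ge i$, and such $b$ lie in $\rr$. These derivatives therefore form an invertible block triangular matrix. The entries of its diagonal blocks are the coefficients of $W_b$ in $T_a$, for $a,b\in\g_{i,j}$. After a bigraded change of basis of the ghosts, these blocks are identity matrices. For reasons of weight, the other monomials of $T_a$ involve only $\Phi$ and generators of $\Delta_1$-weight less than $1-i$.
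\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(3)]
Now the ghosts have $\Delta_1=0$, the antighosts have $\Delta_1=1$, and all generators of $\W_1$ have $\Delta_1\ge1$. Since $\Delta_1(Q)\le1$ and $\Delta_2(T_a)\le\frac12$, we get
\[
Q=\sum_a\big(W_a+c_a+\sigma(a)\big)\varphi_a^*-\frac12\sum_{a,b}\varphi_a^*\varphi_b^*\varphi_{\langle a,b\rangle}.
\]
Here the $c_a$ are constants, $\langle\cdot,\cdot\rangle$ is an antisymmetric bilinear map on $\rr$, and $\sigma$ is a linear map, supported on $\rr_{1/2}$, to the span of the generators of $\Phi$.

As $T_a\in\mm$ and $W_a-J_a\in\mm^2$, we have $c_a=\chi(a)=(f_\circ,a)$. The equation $[Q,Q]=0$ gives $\{T_a,T_b\}=T_{\langle a,b\rangle}$ in $R(\W_1\otimes\Phi)$. Therefore $\langle a,b\rangle=[a,b]$ and $\{\sigma(a),\sigma(b)\}=\omega(a,b)$.

Finally, $\Gamma_1\ge\frac12$ on $\ww_1^-\oplus\ww_1^0$, so this space is $\omega$-orthogonal to $\rr_{1/2}\subset\g^{f_1}\cap\g_{0,\bullet}$. Hence $\rr'(1)=\rr_{1/2}$, and $\omega$ is nondegenerate on $\rr_{1/2}$. So $\sigma$ identifies $\Phi(\rr)$ with $\Phi$, and $Q$ has the form \eqref{eq:Q}.
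\end{proof}

\section{Orbits in type $A$}\label{sec:A}

We use the pyramids of \cite{EK} in the following form. Given a partition $\lambda$ of $N$, choose intervals $I_l\subset\Z$ with $\lambda_l$ elements. Let $\C^N$ have the basis $v_{l,x}$, with $x\in I_l$. Define $fv_{l,x}=v_{l,x-1}$, understood as zero if $x=\min I_l$, and let $v_{l,x}$ have degree $x$.

A map from row $l$ to row $m$ which commutes with $f$ is determined by the image of the top vector. So these maps have a homogeneous basis with distinct degrees, the largest of which is
\begin{equation}\label{eq:top}
\min(\max I_m-\max I_l,\ \min I_m-\min I_l).
\end{equation}
In particular, the grading is good if the intervals are nested.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let the partition $\mu$ be obtained from $\lambda$ by moving a box from row $j$ to row $i<j$. Thus $\lambda_l>\lambda_i$ for $l<i$, and $\lambda_l<\lambda_j$ for $l>j$. We use the alignment of \cite[\S6]{FN}, and define $(f_1,\Gamma_1)$ by the nested intervals
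\[
I_l=\begin{cases}
[\lambda_i-\lambda_l,\ \lambda_i-1]&(l<i),\\
[0,\ \lambda_l-1]&(i\le l\le j),\\
[\lambda_j-\lambda_l,\ \lambda_j-1]&(l>j).
\end{cases}
\]
Let $\Gamma_2$ be the grading obtained by shifting the rows $l\ge j$ by $-1$. Then $f_1\in\g_{-1,-1}$.

As multisets, $[0,\lambda_i-1]\sqcup[-1,\lambda_j-2]=[-1,\lambda_i-1]\sqcup[0,\lambda_j-2]$. After this regrouping of rows $i$ and $j$, the intervals of $\Gamma_2$ are nested and have lengths $\mu_l$. So $\Gamma_2$ is good for an element of $\OO_\mu$, and Lemma~\ref{lem:orbit} provides $f_2$ satisfying \cond.

The eigenvalues of $Z$ on $\g$ are $0$ and $\pm1$, so $\rr=\g^{f_1}\cap\g_{0,1}$ is abelian. By \eqref{eq:top}, it has one basis vector for each $m$ with $i\le m<j$, mapping row $j$ to row $m$. Theorem~\ref{thm:main}\,(3) gives the reduction with charge
\[
Q=\sum_a\big(W_a+(f_\circ,a)\big)\varphi_a^*,
\]
which is a sum of $j-i$ terms.

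Any two partitions comparable in the dominance order are joined by a chain of such moves \cite{Bry}. The general case therefore follows from Corollary~\ref{cor:chain}.
\end{proof}

The next statement gives the isomorphisms of \cite[Conjecture 4]{GJ}. We use Dynkin gradings.

\begin{proposition}\label{prop:hook}
Let $\lambda=[\lambda_1\ge\dots\ge\lambda_n]$, let $1\le s<n$, and put $m=\lambda_{s+1}+\dots+\lambda_n$. Let $f_1\in\sll_N$ have type $[\lambda_1,\dots,\lambda_s,1^m]$, and let $f_\circ\in\sll_m\subset\g^{f_1}$ have type $[\lambda_{s+1},\dots,\lambda_n]$. Then the Drinfeld--Sokolov reduction at $f_\circ$ of the $\sll_m$-currents in $\W_1$ satisfies Theorem~\ref{thm:main}\,(1) with $\OO_2=\OO_\lambda$.
\end{proposition}

\begin{proof}
The two $\sll_2$-triples commute, so \cond\ holds and $Z$ is the Dynkin element of $f_\circ$. Elements of $\g^{f_1}$ acting within the first $s$ Jordan blocks have $Z$-degree $0$, hence $\Gamma_2$-degree $\le0$. Those mapping between a block of size $\lambda_l$, with $l\le s$, and $\C^m$ have $\Gamma_1$-degree $-(\lambda_l-1)/2$ and $Z$-degree at most $(\lambda_{s+1}-1)/2$. So they too have $\Gamma_2$-degree $\le0$. Therefore $\rr=(\sll_m)_{>0}$, and Theorem~\ref{thm:main}\,(3) applies.
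\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
We prove the statement for every vertex algebra $A\in\KL$ over $\V$ and its modules in $\KL$, by induction on $n$ and for all levels at once. Apply Proposition~\ref{prop:hook} with $s=1$. For $M$ in a block, the weights of $\HH^0_{\OO_1}(M)$ are bounded below by Step 1 of Proposition~\ref{prop:transfer}, and $\sll_m$ acts locally finitely. So $\HH^0_{\OO_1}$ takes values in the Kazhdan--Lusztig category of $\sll_m$ at some level. The induction hypothesis for $[\lambda_2,\dots,\lambda_n]$, applied to $\HH^0_{\OO_1}(A)$, completes the proof.
\end{proof}

\section{Orbits in the other types}\label{sec:other}

\begin{definition}\label{def:hom}
A \emph{homogeneous reduction from $\OO_1$ to $\OO_2$} is a charge $Q$ of $\W_1\otimes F$, for some free field algebra $F$, which satisfies \eqref{eq:stages} and has weight $1$ for a real Hamiltonian $\Delta$ of the following kind.
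\begin{itemize}
\item On $\W_1$, we have $\Delta=\Delta_1-y_{(0)}$ for some $y\in\W_1$.
\item The generators of $F$ are homogeneous, and the bosonic ones have positive weight.
\end{itemize}
\end{definition}

The first condition corresponds to adding $\partial y$ to the stress tensor. Nothing is assumed about the form of $Q$, the weights of the ghosts, or the behaviour on modules. The charges of Theorem~\ref{thm:main} are homogeneous, with $y=W_Z$.

Recall that an orbit is \emph{distinguished} if the centraliser of its $\sll_2$-triple is zero. We use the following facts of Bala--Carter theory \cite[\S8.2]{CM}.
\begin{itemize}
\item Every nilpotent element is distinguished in the derived algebra of a Levi subalgebra.
\item The Dynkin grading of a distinguished orbit is a $\Z$-grading with $\dim\g_0=\dim\g_1$.
\item A grading in which all simple roots have degree $0$ or $1$ satisfies $\dim\g_0\ge\dim\g_1$. If equality holds, it is the Dynkin grading of a distinguished orbit.
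\end{itemize}

\begin{proposition}\label{prop:nogo}
If $\OO_1$ is distinguished and there is a homogeneous reduction from $\OO_1$ to $\OO_2$, then $\dim\OO_2\le\dim\OO_1$.
\end{proposition}

\begin{proof}
Every good grading for $f_1$ is a Dynkin grading, and $\g^{f_1}\subset\g_{\le-1}$. So $\W_1$ has $\dim\g^{f_1}$ free generators, all of integer weight at least $2$. In particular $y_{(0)}$ raises $\Delta_1$ strictly. Thus $\Delta$ preserves the separated filtration by the subspaces $\{\Delta_1\ge n\}$ and acts as $\Delta_1$ on its associated graded. Being diagonalisable, $\Delta$ has the same character on $\W_1$ as $\Delta_1$.

Consequently $\W_1\otimes F$ has finite-dimensional weight spaces, and only finitely many weights lie below any given bound. By \eqref{eq:stages}, the character of $\W_2$ for the induced Hamiltonian equals the Euler characteristic of $\W_1\otimes F$. We compute both.

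A $\beta\gamma$-system with weights $(\theta,1-\theta)$, where $0<\theta<1$, and a $bc$-system with weights $(s,1-s)$ contribute respectively
\[
\prod_{n\ge0}\frac1{(1-q^{n+\theta})(1-q^{n+1-\theta})}\qquad\text{and}\qquad\prod_{n\ge0}(1-q^{n+s})(1-q^{n+1-s}).
\]
The second product vanishes if $s\in\Z$, which is impossible because $\W_2\ne0$. So $F$ contributes $\pm q^c$ times factors $(1-q^\nu)^{\pm1}$ with $\nu>0$ and $\nu\notin\Z$. The Euler characteristic is therefore
\begin{equation}\label{eq:euler}
\pm q^c\prod_{\nu>0}(1-q^\nu)^{-m(\nu)},\qquad m(\nu)=\dim\g^{f_1}\ \text{ for all large }\nu\in\Z.
\end{equation}

On the other side, $R(\W_2)$ is a polynomial ring in $\dim\g^{f_2}$ variables. It is graded by $\Delta$, with finite-dimensional pieces and weights bounded below. As it is a domain, it has no negative weights and its weight zero part is $\C$. So it is a polynomial ring on homogeneous elements of weights $d_i>0$, for $1\le i\le\dim\g^{f_2}$.

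Li's filtration \cite{Li} on $\W_2$ is separated and $\Delta$-stable. Since $\W_2$ is freely generated, its associated graded is the free differential algebra on $R(\W_2)$. The character of $\W_2$ is thus
\[
\prod_i\prod_{n\ge0}(1-q^{n+d_i})^{-1}.
\]
The exponents $m(\nu)$ in \eqref{eq:euler} are determined by the series, so $m(\nu)\le\dim\g^{f_2}$ for all $\nu$. Hence $\dim\g^{f_1}\le\dim\g^{f_2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
(1) If $\OO_1$ is distinguished, Proposition~\ref{prop:nogo} excludes all $\OO_2>\OO_1$.

Otherwise, choose $f_1\in\OO_1$ distinguished in $\ls'=[\ls,\ls]$, where $\ls$ is a standard Levi subalgebra of corank $c>0$. We may assume that its Dynkin grading on $\ls'$ gives degree $0$ or $1$ to each simple root of $\ls$. Extend this to a grading $\Gamma_2$ of $\g$ by giving degree $1$ to the other $c$ simple roots. Then
\[
\dim\g_1\ge\dim\ls'_1+c=\dim\ls'_0+c=\dim\g_0.
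\]
So equality holds, and $\Gamma_2$ is the Dynkin grading of a distinguished orbit $\OO_2\ne\OO_1$. As $f_1$ has $\Gamma_2$-degree $-1$, Lemma~\ref{lem:orbit} and Theorem~\ref{thm:main} give $\OO_1<\OO_2$ and a homogeneous reduction.

(2) Outside types $A$, $B_2$ and $B_3$, there is a distinguished orbit which is not regular. One may take $[2n-3,3,1]$ in $B_n$ for $n\ge4$, $[2n-2,2]$ in $C_n$ for $n\ge3$, $[2n-3,3]$ in $D_n$ for $n\ge4$, and the subregular orbit in the exceptional types. By (1), no chain joins it to the regular orbit.

In type $A$, the required chains were constructed in \S\ref{sec:A}. In $\so_5$ and $\so_7$, the orbits are totally ordered:
\begin{gather*}
[1^5]<[2^2,1]<[3,1^2]<[5],\\
[1^7]<[2^2,1^3]<[3,1^4]<[3,2^2]<[3^2,1]<[5,1^2]<[7].
\end{gather*}
At each step, the larger orbit contains the regular nilpotent elements of a semisimple subalgebra $\mathfrak s$, and the smaller orbit contains a sum of some negative simple root vectors of $\mathfrak s$. For $\so_5$, take successively $\mathfrak s=\sll_2$, $\so_4$, $\so_5$. For $\so_7$, take
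\[
\mathfrak s=\sll_2,\quad\so_4,\quad\so_3\oplus\sll_2,\quad\so_3\oplus\so_4,\quad\so_6,\quad\so_7.
\]
Here $\sll_2$ is a simple factor of $\so_4$. Such a sum has degree $-1$ for the Dynkin grading of the larger orbit. So Lemma~\ref{lem:orbit} and Theorem~\ref{thm:main} apply at every step.
\end{proof}

\begin{thebibliography}{CKLSS}

\bibitem[Ara]{Ara15} T. Arakawa, \emph{Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $\W$-algebras}, Int. Math. Res. Not. (2015), 11605--11666.

\bibitem[AKM]{AKM} T. Arakawa, T. Kuwabara and F. Malikov, \emph{Localization of affine W-algebras}, Comm. Math. Phys. 335 (2015), 143--182.

\bibitem[Bry]{Bry} T. Brylawski, \emph{The lattice of integer partitions}, Discrete Math. 6 (1973), 201--219.

\bibitem[BN]{BN} D. Butson and S. Nair, \emph{Inverse Hamiltonian reduction for affine W-algebras in type A}, arXiv:2508.18248.

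\bibitem[CM]{CM} D. Collingwood and W. McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[CFLN]{CFLN} T. Creutzig, J. Fasquel, A. R. Linshaw and S. Nakatsuka, \emph{On the structure of W-algebras in type A}, Jpn. J. Math. 20 (2025), 1--111.

\bibitem[CKLSS]{CKLSS} T. Creutzig, V. Kovalchuk, A. R. Linshaw, A. Song and U. R. Suh, \emph{$D_4$-ality of $\mathcal N=2$ $\W$-superalgebras}, arXiv:2612.08865.

\bibitem[EK]{EK} A. Elashvili and V. Kac, \emph{Classification of good gradings of simple Lie algebras}, Amer. Math. Soc. Transl. Ser. 2, 213 (2005), 85--104.

\bibitem[FKN]{FKN} J. Fasquel, V. Kovalchuk and S. Nakatsuka, \emph{On Virasoro-type reductions and inverse Hamiltonian reductions for $W$-algebras and $W_\infty$-algebras}, arXiv:2411.10694.

\bibitem[FN]{FN} J. Fasquel and S. Nakatsuka, \emph{Quantum Hamiltonian reductions for $\W$-algebras}, arXiv:2512.18743.

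\bibitem[Feh]{Feh} Z. Fehily, \emph{Inverse reduction for hook-type W-algebras}, arXiv:2306.14673.

\bibitem[FF]{FF90} B. Feigin and E. Frenkel, \emph{Quantization of the Drinfeld--Sokolov reduction}, Phys. Lett. B 246 (1990), 75--81.

\bibitem[GJ]{GJ} N. Genra and T. Juillard, \emph{Reduction by stages for affine W-algebras}, arXiv:2501.04501.

\bibitem[GGS1]{GGS17} R. Gomez, D. Gourevitch and S. Sahi, \emph{Generalized and degenerate Whittaker models}, Compos. Math. 153 (2017), 223--256.

\bibitem[GGS2]{GGS21} R. Gomez, D. Gourevitch and S. Sahi, \emph{Whittaker supports for representations of reductive groups}, arXiv:1610.00284.

\bibitem[KRW]{KRW03} V. Kac, S.-S. Roan and M. Wakimoto, \emph{Quantum reduction for affine superalgebras}, Comm. Math. Phys. 241 (2003), 307--342.

\bibitem[KW]{KW04} V. Kac and M. Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. 185 (2004), 400--458.

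\bibitem[Li]{Li} H. Li, \emph{Abelianizing vertex algebras}, Comm. Math. Phys. 259 (2005), 391--411.

\bibitem[MR]{MR} J. O. Madsen and E. Ragoucy, \emph{Secondary quantum Hamiltonian reductions}, Comm. Math. Phys. 185 (1997), 509--541.

\end{thebibliography}

\end{document}
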